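\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amssymb,amsthm,booktabs,tikz}
\usepackage[hmargin={26mm,26mm},vmargin={30mm,35mm}]{geometry}
\usepackage[colorlinks,allcolors={blue}]{hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\Real}{\mathbb{R}}
\newcommand{\Th}{\mathcal{T}_h}
\newcommand{\Eh}{\mathcal{E}_h}
\newcommand{\Ehi}{\mathcal{E}_h^{\rm i}}
\newcommand{\Vh}{\mathcal{V}_h}
\newcommand{\Ts}{\mathcal{T}_\star}
\newcommand{\G}{\mathbb{G}}
\DeclareMathOperator{\GRAD}{\bf grad}
\DeclareMathOperator{\ROT}{rot}

\begin{document}

\title{Homological analysis of the cubic Stokes complex:\\ a counterexample to the dimension conjecture for $C^1$ cubic splines}
\author{Claude}
\date{Autonomous unpublished manuscript}
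\maketitle

\begin{abstract}
The $C^1$ piecewise cubic functions on a planar triangulation form the head of a conforming Stokes complex. A conjecture going back to Strang and Schumaker states that their dimension is $3V_B+2V_I+1+\sigma$, where $V_B$, $V_I$ and $\sigma$ count the boundary, interior and singular vertices. Equivalently, singular vertices would be the only source of spurious cohomology in this complex. We disprove the conjecture with a triangulation that has $24$ vertices and can be checked by hand. We then show that it also fails on a non-degenerate triangulation, and that no formula made of local contributions can give the dimension. In the opposite direction, we prove the conjecture under a convexity assumption that covers all acute triangulations of convex polygons.
\end{abstract}

\section{Introduction}

Discrete Stokes complexes underlie divergence-free methods for incompressible flows and conforming methods for plates. They are also the input from which the Bernstein--Gelfand--Gelfand (BGG) construction produces Hessian and elasticity complexes \cite{AH21}. The first thing to establish about such a complex is its cohomology. For a fully discrete Stokes complex on polygonal meshes, this was done by Di Pietro, Droniou, Hu and Leroy \cite{DDHL25}. For the conforming complex made of all piecewise polynomials of a given degree, the question is much older, and we address here its cubic case.
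\smallskip

Let $\Th$ be a triangulation of a simply connected polygon $\Omega$, and denote by $S^r_d(\Th)$ the space of $C^r$ functions that are polynomials of degree $\le d$ on each triangle. The \emph{cubic Stokes complex} is
\begin{equation}\label{eq:stokes}
0\longrightarrow S^1_3(\Th)\xrightarrow{\ \GRAD\ } S^0_2(\Th)^2\xrightarrow{\ \ROT\ }\mathcal{P}^1(\Th)\longrightarrow 0,
\end{equation}
where $\mathcal{P}^1(\Th)$ is the space of broken affine functions and $\ROT\boldsymbol v=\partial_1v_2-\partial_2v_1$. Up to a rotation, its last two spaces form the quadratic Scott--Vogelius pair without boundary conditions \cite{SV85,AQ92}.

An interior vertex is \emph{singular} if exactly four edges meet there and they lie on two lines. With $V_B$, $V_I$ and $\sigma$ the numbers of boundary, interior and singular vertices, the conjecture in question is that
\begin{equation}\label{eq:conjecture}
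\dim S^1_3(\Th)=3V_B+2V_I+1+\sigma\qquad\text{for every triangulation $\Th$.}
\end{equation}
This is equivalent to the cokernel of $\ROT$ in \eqref{eq:stokes} having dimension $\sigma$.
\smallskip

The problem of finding $\dim S^1_d(\Th)$ was raised by Strang in 1973 \cite{Str73}. Schumaker \cite{Sch79} proved a general lower bound, which for $d=3$ is the right-hand side of \eqref{eq:conjecture}. The bound is attained on all triangulations for $d\ge5$ by Morgan and Scott \cite{MS75}, and for $d=4$ by Alfeld, Piper and Schumaker \cite{APS87}. For $d=2$ it is not, as shown by the Morgan--Scott triangulation; see \cite[Chapter 9]{LS07}.

For $d=3$, the formula holds for generic vertex positions by the work of Billera \cite{Bil88} and Whiteley \cite{Whi91}, and on special classes of meshes such as that of \cite{Far06}. The general case is a prominent problem of spline theory \cite{Alf00,LS07} and, to the best of our knowledge, it has remained open. It is also the case $r=1$ of the conjecture of Schenck and Stiller \cite{SS02} that the lower bound for $S^r_d$ is attained when $d\ge2r+1$. The known counterexamples to the latter have $r\ge2$ \cite{YS19,SSY20}.
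\smallskip

We prove three results.
\begin{itemize}
\item Conjecture \eqref{eq:conjecture} is false (Theorem \ref{th:counterexample}). On shape-regular quasi-uniform meshes, the error in the formula can be proportional to the number of triangles (Corollary \ref{cor:many}).
\item It cannot be repaired by excluding degenerate edges, nor by replacing $\sigma$ with any other sum of local terms (Theorem \ref{th:norepair}).
\item It is true for meshes with convex vertex stars whose only degeneracies are singular vertices (Theorem \ref{th:convex}).
\end{itemize}
The proofs start from the classical Bernstein--B\'ezier smoothness conditions and do not rely on computer calculations. The third result uses the sign-counting lemma from Cauchy's rigidity theorem; the analogy between splines and rigidity is due to Whiteley \cite{Whi91}.

Section \ref{sec:setting} fixes the notation. Section \ref{sec:homology} describes the cohomology of \eqref{eq:stokes} through a linear system on the edges, and treats convex stars. The counterexample is in Section \ref{sec:counterexample}. In Section \ref{sec:norepair} we extend it outwards, layer by layer, to obtain the non-degenerate and non-local examples.

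\section{Discrete setting}\label{sec:setting}

\subsection{Mesh}

All triangulations are conforming and cover a polygon homeomorphic to a closed disc. We denote by $\Vh$, $\Eh$ and $\Ehi$ the sets of vertices, edges and interior edges. Euler's formula gives
\begin{equation}\label{eq:euler}
\#\Th=2V_I+V_B-2,\qquad \#\Ehi=3V_I+V_B-3.
\end{equation}
The \emph{star} of a vertex $a$ is the union of the closed triangles containing $a$. Its \emph{link} is the union of their sides opposite to $a$.

Set $[a,b,c]:=\det(b-a,c-a)$, and let $D_T>0$ be twice the area of the triangle $T$. An interior edge $ab$ belongs to two positively oriented triangles $T=(a,b,c)$ and $T'=(a,d,b)$. We call $c$ and $d$ its \emph{apexes} and define
\begin{equation}\label{eq:nu}
N_{ba}:=[b,c,d],\qquad N_{ab}:=[a,d,c],\qquad
\nu_{ba}:=\frac{N_{ba}}{D_TD_{T'}},\qquad \nu_{ab}:=\frac{N_{ab}}{D_TD_{T'}}.
\end{equation}
The number $N_{ba}$ is positive, zero or negative according to whether the angle of $T\cup T'$ at $b$ is smaller than, equal to or larger than $\pi$. Moreover,
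\begin{equation}\label{eq:sumN}
N_{ab}+N_{ba}=D_T+D_{T'}>0.
\end{equation}
The edge is \emph{degenerate at $b$} if $N_{ba}=0$. As in \cite{AS90}, a triangulation is \emph{non-degenerate} if it has no degenerate edge. Such a triangulation has no singular vertex.

\subsection{Polynomial spaces}

We use the Bernstein--B\'ezier form of cubics \cite[Chapter 2]{LS07}. Let $s$ be a continuous piecewise cubic whose gradient is single-valued at each vertex. Its coefficient at a vertex $a$ is $s(a)$, and its coefficient at the point $(2a+b)/3$ of an edge $ab$ is
\[
c_{ab}:=s(a)+\tfrac13\GRAD s(a)\cdot(b-a).
\]
The only other coefficient on $T\in\Th$ is the one at the centroid, denoted by $m_T$. Such functions are therefore freely parametrised by $(s(a),\GRAD s(a))_{a\in\Vh}$ and $(m_T)_{T\in\Th}$.

Of the three conditions for $C^1$ continuity across an interior edge $ab$, the two next to the endpoints already hold. The third is
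\[
m_{T'}=\lambda_ac_{ab}+\lambda_bc_{ba}+\lambda_cm_T,
\]
where $(\lambda_a,\lambda_b,\lambda_c)=(N_{ba},N_{ab},-D_{T'})/D_T$ are the barycentric coordinates of $d$ with respect to $T$. Hence $s\in S^1_3(\Th)$ if and only if
\begin{equation}\label{eq:C1}
\frac{m_T}{D_T}+\frac{m_{T'}}{D_{T'}}=\nu_{ba}\,c_{ab}+\nu_{ab}\,c_{ba}\qquad\forall ab\in\Ehi.
\end{equation}

\section{Homological properties of the cubic Stokes complex}\label{sec:homology}

\subsection{Reduction to a system on the edges}

Consider real functions $x$ on the unoriented edges, so that $x_{ab}=x_{ba}$. We call $x$ a \emph{mode} if it vanishes on the boundary edges and satisfies the \emph{triangle equations}
\begin{equation}\label{eq:T}
x_{ab}+x_{bc}+x_{ca}=0\qquad\forall (a,b,c)\in\Th
\end{equation}
and the \emph{vertex equations}
\begin{equation}\label{eq:V}
\sum_{b\,:\,ab\in\Ehi}x_{ab}\,\nu_{ba}\,(1,b)=0\ \text{ in }\Real^3\qquad\forall a\in\Vh.
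\end{equation}
The space of modes is denoted by $X(\Th)$.

\begin{lemma}[Dimension and cohomology]\label{lem:reduction}
It holds
\begin{equation}\label{eq:dim}
\dim S^1_3(\Th)=3V_B+2V_I+1+\dim X(\Th).
\end{equation}
The cohomology spaces of \eqref{eq:stokes} have dimensions $1$, $0$ and $\dim X(\Th)$.
\end{lemma}

\begin{proof}
i) \emph{Dimension.} By \eqref{eq:C1}, $S^1_3(\Th)$ is the kernel of a matrix with $3\#\Vh+\#\Th$ columns and $\#\Ehi$ rows. Let $x$ vanish on the boundary edges. Multiplying \eqref{eq:C1} by $x_{ab}$ and summing gives
\begin{equation}\label{eq:identity}
\sum_{T=(a,b,c)\in\Th}\frac{m_T}{D_T}\,(x_{ab}+x_{bc}+x_{ca})
=\sum_{a\in\Vh}\ \sum_{b\,:\,ab\in\Ehi}x_{ab}\,\nu_{ba}\,c_{ab}.
\end{equation}
In this combination of the rows, the coefficients of all $m_T$, $s(a)$ and $\GRAD s(a)$ vanish exactly when \eqref{eq:T} and \eqref{eq:V} hold. The rank of the matrix is thus $\#\Ehi-\dim X(\Th)$, and \eqref{eq:dim} follows from \eqref{eq:euler}.
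\medskip\\
ii) \emph{Cohomology.} The kernel of $\GRAD$ consists of the constants. As $\Omega$ is simply connected, a field in $S^0_2(\Th)^2$ with vanishing $\ROT$ has a potential, and this potential lies in $S^1_3(\Th)$. Since $2\#\Eh-3\#\Th=V_B$, the cokernel of $\ROT$ has dimension
\[
3\#\Th-2(\#\Vh+\#\Eh)+\dim S^1_3(\Th)-1=\dim S^1_3(\Th)-(3V_B+2V_I+1).\qedhere
\]
\end{proof}

The next lemma recovers Schumaker's lower bound in this language.

\begin{lemma}[Singular modes]\label{lem:singular}
Let $a$ be a singular vertex with neighbours $b_1,\dots,b_4$ in cyclic order. The function $x^a$ equal to $(-1)^i$ on $ab_i$ and to zero on all other edges is a mode. Every mode coincides with a multiple of $x^a$ on these four edges. The modes attached to distinct singular vertices have disjoint supports.
\end{lemma}

\begin{proof}
The triangle equations are clear, and \eqref{eq:V} holds at $b_i$ because $\nu_{ab_i}=0$. After an affine change of coordinates, $a=0$ and the neighbours are $(r_1,0)$, $(0,r_2)$, $(-r_3,0)$, $(0,-r_4)$ with $r_i>0$. By \eqref{eq:sumN}, $\nu_{b_ia}=r_i^{-1}(r_{i-1}^{-1}+r_{i+1}^{-1})$ with indices modulo $4$, which gives \eqref{eq:V} at $a$. These four coefficients are nonzero and the vectors $(1,b_i)$ span $\Real^3$, so the equation at $a$ has a one-dimensional solution space. Finally, by \eqref{eq:sumN} no edge is degenerate at both ends, so no edge joins two singular vertices.
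\end{proof}

Conjecture \eqref{eq:conjecture} thus states that the singular modes span $X(\Th)$.

\subsection{Meshes with convex stars}

\begin{theorem}[Dimension formula under convexity]\label{th:convex}
Assume that
\begin{itemize}
\item[(a)] the link of each vertex lies on the boundary of the convex hull of its star;
\item[(b)] edges are degenerate only at singular vertices.
\end{itemize}
Then $\dim S^1_3(\Th)=3V_B+2V_I+1+\sigma$. In particular, if $\Omega$ is convex and all triangles are acute, then $\dim S^1_3(\Th)=3V_B+2V_I+1$ and $\ROT$ is onto in \eqref{eq:stokes}.
\end{theorem}

\begin{proof}
We use Cauchy's lemma \cite{AZ18}: if each edge of a nonempty simple plane graph without isolated vertices carries a sign, then there is a vertex around which the cyclic sequence of signs changes at most twice.

Let $x$ be a mode. By Lemma \ref{lem:singular}, after subtracting singular modes we can assume that $x$ vanishes on every edge with a singular endpoint. Suppose that $x\ne0$. Apply Cauchy's lemma to the graph formed by the edges where $x\neq0$, signed by $x$. Let $a$ be the resulting vertex, and $b_1,\dots,b_m$ its neighbours in this graph, in cyclic order.

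By (a), the angle of the star of $a$ at $b_i$ is at most $\pi$, and by (b) it differs from $\pi$. Hence $\nu_{b_ia}>0$, and $b_i$ is a corner of the convex hull of the star. Since the link is a simple arc or cycle in the boundary of the hull, these corners occur on that boundary in the order $b_1,\dots,b_m$.

There are at most two sign changes, so the $b_i$ with $x_{ab_i}>0$ are cyclically consecutive. We can therefore find an affine function $f$ such that $x_{ab_i}f(b_i)>0$ for all $i$. This gives $\sum_ix_{ab_i}\nu_{b_ia}f(b_i)>0$, contradicting \eqref{eq:V}. Thus $x=0$ and $\dim X(\Th)=\sigma$.

In an acute triangulation all the numbers $N_{ab}$ are positive, so (b) holds and $\sigma=0$. If moreover $\Omega$ is convex, each star is a polygon with no angle larger than $\pi$. It is then convex, and (a) holds.
\end{proof}

\section{The counterexample}\label{sec:counterexample}

\begin{theorem}[Failure of the dimension formula]\label{th:counterexample}
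There is a triangulation $\Ts$ of a convex hexagon, with integer vertex coordinates, such that $V_B=6$, $V_I=18$, $\sigma=0$ and
\[
\dim S^1_3(\Ts)=56>55=3V_B+2V_I+1+\sigma.
\]
\end{theorem}

\begin{proof}
The mesh is defined in Section \ref{sec:mesh} and the dimension is computed in Section \ref{sec:proof.counterexample}.
\end{proof}

\subsection{Symmetric meshes}

We denote the coordinates in the plane by $(\alpha,\beta)$. For $a=(\alpha,\beta)$, set
\[
\bar a:=(\alpha+\beta,-\beta),\qquad a':=(-\alpha,\alpha+\beta).
\]
If the coordinate axes are drawn at an angle of $60^\circ$, these maps are the orthogonal reflections in the axes. They generate a dihedral group $\G$ of order $6$, which preserves areas and has the \emph{sector} $\{\alpha\ge0,\ \beta\ge0\}$ as a fundamental domain.

A triangulation is \emph{symmetric} if it is invariant under $\G$. The numbers \eqref{eq:nu} are then invariant too. A function $x$ on its edges is \emph{odd} if $x_{g(a)g(b)}=\det(g)\,x_{ab}$ for all $g\in\G$. For odd $x$, it suffices to check \eqref{eq:T} and \eqref{eq:V} once per orbit, with the following simplifications.
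\begin{itemize}
\item If a reflection maps an edge to itself, $x$ vanishes on that edge. If it maps a triangle to itself, \eqref{eq:T} holds on that triangle.
\item Let $a$ lie on the axis $\beta=0$. The terms of \eqref{eq:V} for $b=(\alpha_b,\beta_b)$ and $\bar b$ add up to $x_{ab}\nu_{ba}\beta_b\,(0,-1,2)$. The other axis is similar, so the vertex equation reduces to
\begin{equation}\label{eq:Vaxis}
\sum_{b\,:\,\beta_b>0}x_{ab}\,\nu_{ba}\,\beta_b=0\quad\text{if }\beta_a=0,
\qquad
\sum_{b\,:\,\alpha_b>0}x_{ab}\,\nu_{ba}\,\alpha_b=0\quad\text{if }\alpha_a=0.
\end{equation}
\end{itemize}

\subsection{Description of the mesh}\label{sec:mesh}

The vertices of $\Ts$ are the images under $\G$ of
\[
t=(0,2),\quad w=(10,0),\quad z=(10,1),\quad v=(66,0),\quad u=(0,66),\quad p=(66,66).
\]
The orbits of $z$ and $p$ have six points and the others three. We will need
\[
\bar t=(2,-2),\quad \bar z=(11,-1),\quad z'=(-10,11),\quad \bar p=(132,-66),\quad p'=(-66,132).
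\]
The $40$ triangles are the central one, with vertex set $\G t$, and the images of
\begin{gather*}
(t,w,z),\quad(z,v,u),\quad(v,p,u),\\
(t,\bar t,w),\quad(w,\bar z,z),\quad(\bar z,v,z),\quad(v,\bar p,p),\qquad
(t,z,z'),\quad(z,u,z'),\quad(u,p,p').
\end{gather*}
The edges $t\bar t$, $z\bar z$, $p\bar p$ cross the first axis at $\alpha=1$, $10.5$, $99$. The edges $zz'$, $pp'$ cross the second one at $\beta=6$, $99$. All the listed triangles are positively oriented and fit together as in Figure \ref{fig:sector}, so they triangulate the convex hexagon with vertex set $\G p$.

The vertices $t$, $z$, $v$, $u$ have six neighbours. The vertex $w$ has four, but $t$, $w$, $\bar z$ are not collinear. Hence $\sigma=0$.

\begin{figure}[htb]
\centering
\begin{tikzpicture}[x={(1.1cm,0cm)},y={(0.55cm,0.953cm)}]
\draw[dashed] (0,0)--(6.2,0) node[right]{$\beta=0$};
\draw[dashed] (0,0)--(0,6) node[above]{$\alpha=0$};
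\coordinate (t) at (0,1.4); \coordinate (w) at (2.2,0); \coordinate (z) at (2.4,1.2);
\coordinate (v) at (4.6,0); \coordinate (u) at (0,4.6); \coordinate (p) at (3.7,3.7);
\draw[thick] (t)--(w)--(z)--cycle (z)--(v)--(u)--cycle (v)--(p)--(u);
\draw[gray] (t)--(0.7,0) (3,0)--(z)--(0,2.4) (5.55,0)--(p)--(0,5.55);
\foreach \a/\pos in {t/left,w/below,z/above right,v/below,u/left,p/above right}
  {\fill (\a) circle (1.8pt); \node[\pos] at (\a) {$\a$};}
\end{tikzpicture}
\caption{The part of $\Ts$ in the sector, not to scale. Grey segments are halves of edges that cross an axis. The mode $x^\star$ is supported on the black edges and their images.}
\label{fig:sector}
\end{figure}

\begin{table}[htb]
\centering
\begin{tabular}{ccrrrrr}
\toprule
Edge $ab$ & Apexes & \multicolumn{2}{c}{Values of $D$} & $N_{ab}$ & $N_{ba}$ & $x^\star_{ab}$\\
\midrule
$tw$ & $\bar t,\ z$ & $36$ & $10$ & $38$ & $8$ & $-9$\\
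$wz$ & $t,\ \bar z$ & $10$ & $1$ & $-8$ & $19$ & $1$\\
$tz$ & $w,\ z'$ & $10$ & $80$ & $70$ & $20$ & $8$\\
$zv$ & $\bar z,\ u$ & $111$ & $3630$ & $45$ & $3696$ & $185/14$\\
$zu$ & $v,\ z'$ & $3630$ & $1200$ & $540$ & $4290$ & $-280/13$\\
$vu$ & $z,\ p$ & $3630$ & $4356$ & $3696$ & $4290$ & $1515/182$\\
$vp$ & $\bar p,\ u$ & $4356$ & $4356$ & $0$ & $8712$ & $-765/154$\\
$up$ & $v,\ p'$ & $4356$ & $4356$ & $0$ & $8712$ & $-480/143$\\
\bottomrule
\end{tabular}
\caption{The determinants in \eqref{eq:nu} and the mode $x^\star$, for the edges of $\Ts$ contained in the sector.}
\label{tab:data}
\end{table}

\subsection{Proof of Theorem \ref{th:counterexample}}\label{sec:proof.counterexample}

By Lemma \ref{lem:reduction}, we have to show that $\dim X(\Ts)=1$.
\medskip\\
i) \emph{Existence of a mode.} Let $x^\star$ be the odd function given by Table \ref{tab:data}. It vanishes on the edges that cross an axis, and so on the boundary edges. The three triangle equations to be checked are
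\[
-9+1+8=0,\qquad \frac{185}{14}-\frac{280}{13}+\frac{1515}{182}=0,\qquad
\frac{1515}{182}-\frac{765}{154}-\frac{480}{143}=0.
\]
At the vertices on the axes, the sums in \eqref{eq:Vaxis} are
\begin{align*}
t:&\quad -9\cdot\frac{8}{360}\cdot10+8\cdot\frac{20}{800}\cdot10=-2+2=0,\\
w:&\quad -9\cdot\frac{38}{360}\cdot2+\frac{19}{10}=0,\\
v:&\quad \frac{185}{14}\cdot\frac{45}{111\cdot3630}+\frac{1515}{182}\cdot\frac{4290\cdot66}{3630\cdot4356}-\frac{765}{154}\cdot\frac{8712\cdot66}{4356^2}=\frac{5+505-510}{3388}=0,\\
u:&\quad -\frac{280}{13}\cdot\frac{540\cdot10}{3630\cdot1200}+\frac{1515}{182}\cdot\frac{3696\cdot66}{3630\cdot4356}-\frac{480}{143}\cdot\frac{8712\cdot66}{4356^2}=\frac{-42+202-160}{1573}=0.
\end{align*}
At $z$, the neighbours $w$, $t$, $v$, $u$ contribute to \eqref{eq:V} the sum
\[
-\frac45\,(1,10,0)+\frac7{10}\,(1,0,2)+\frac4{33}\,(1,66,0)-\frac7{330}\,(1,0,66)=0.
\]
At $p$, the equation holds because $\nu_{vp}=\nu_{up}=0$. Thus $x^\star$ is a nonzero mode, which already disproves \eqref{eq:conjecture}.
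\medskip\\
ii) \emph{Uniqueness.} Let $x$ be any mode, not necessarily odd. The equation at $w$ has four unknowns and rank $3$. So, around each of the three images of $w$, $x$ is a multiple of $x^\star$. The triangle equations on the images of $(t,\bar t,w)$ and $(w,\bar z,z)$ then show that $x$ vanishes on the images of $t\bar t$ and $z\bar z$.

Subtract a multiple of $x^\star$ so that $x$ vanishes around $w$. Then $x_{tz}=0$ by \eqref{eq:T}. The equation at $t$ now involves only the independent vectors $(1,w')$ and $(1,z')$, so $x_{tw'}=0$ and $x$ vanishes around $w'$. The same argument at $\bar t$ applies to the third image of $w$. By \eqref{eq:T}, $x$ also vanishes on the images of $tz$ and $zz'$.

At each image of $z$ two terms remain in \eqref{eq:V}, so $x$ vanishes on the images of $zv$ and $zu$, and by \eqref{eq:T} on those of $vu$. Two terms then remain at each image of $v$ and $u$, and we conclude that $x=0$.\qed

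\begin{corollary}[Large spurious cohomology]\label{cor:many}
Every triangulation with $n$ triangles has a refinement $\Th$ such that
\[
\dim S^1_3(\Th)\ge3V_B+2V_I+1+\sigma+n.
\]
The refinement subdivides each triangle by an affine image of one fixed pattern, so it preserves shape regularity and quasi-uniformity.
\end{corollary}

\begin{proof}
Place $\Ts$ in the interior of a triangle and triangulate the remaining region without adding vertices. This is the pattern. Since $x^\star$ vanishes on the boundary of $\Ts$ and satisfies \eqref{eq:V} at its boundary vertices, each of the $n$ copies of $x^\star$ extends by zero to a mode of $\Th$. These copies have disjoint supports and are nonzero on the copies of $wz$, where all singular modes vanish. Hence $\dim X(\Th)\ge\sigma+n$.
\end{proof}

\section{Non-degenerate and non-local counterexamples}\label{sec:norepair}

The edges $vp$ and $up$ of $\Ts$ are degenerate. One could hope to save \eqref{eq:conjecture} by excluding such edges, or by counting more local configurations along with the singular vertices. Neither is possible.

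For $a\in\Vh$ and an integer $R\ge1$, let $\Th^{a,R}$ be the set of triangles whose three vertices can be reached from $a$ along at most $R$ edges. A \emph{local formula} consists of an integer $R$ and a real function $\Phi$ such that
\begin{equation}\label{eq:local}
\dim S^1_3(\Th)=\sum_{a\in\Vh}\Phi(a,\Th^{a,R})\qquad\text{for every triangulation $\Th$.}
\end{equation}
The function $\Phi$ may depend in any way on the combinatorics and the coordinates of $\Th^{a,R}$. Since $1=\#\Vh-\#\Eh+\#\Th$, the right-hand side of \eqref{eq:conjecture} has this form with $R=1$. So do the formulas for $\dim S^1_d(\Th)$ with $d\ge4$.

\begin{theorem}[The formula cannot be repaired]\label{th:norepair}
\leavevmode
\begin{itemize}
\item[(i)] There is a non-degenerate triangulation of a triangle, with $30$ vertices, on which the formula in \eqref{eq:conjecture} fails.
\item[(ii)] There is no local formula for $\dim S^1_3(\Th)$.
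\end{itemize}
\end{theorem}

\begin{proof}
The two points are proved in Sections \ref{sec:nondegenerate} and \ref{sec:nonlocal}.
\end{proof}

\subsection{Preliminary results on the extension of modes}

From here on, $v=(1/\xi,0)$, $u=(0,1/\eta)$ and $z=(\alpha,\beta)$ are variable points, with $\xi,\eta,\alpha,\beta>0$. We set
\[
A:=2\alpha+\beta,\quad B:=\alpha+2\beta,\quad
n_v(\xi,\eta):=1-(\alpha+\beta)\xi+\beta\eta,\quad
n_u(\xi,\eta):=1-(\alpha+\beta)\eta+\alpha\xi.
\]
Whenever we add a triangle to a mesh, we also add its images under $\G$.

A \emph{core} consists of a symmetric triangulation, bounded by the hexagon formed by the images of the edge $vu$, and of an odd function $x$ on all its edges. We require \eqref{eq:T} on all triangles and \eqref{eq:V} at all interior vertices. The value $x_{vu}$ need not be zero.

We will use \eqref{eq:identity} with the polynomial $s=\alpha\beta(\alpha+\beta)$. It changes sign under the reflections of $\G$, so for odd $x$ the terms of \eqref{eq:identity} are constant along orbits. By homogeneity,
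\begin{equation}\label{eq:cubic}
c_{ab}=\tfrac13\GRAD s(a)\cdot b,\qquad \GRAD s(z)=(\beta A,\alpha B),\qquad \GRAD s(v)=(0,\xi^{-2}).
\end{equation}
On the triangle with vertices $v$, $z$, $u$, the coefficient $m_T$ is the value of the polar form of $s$ at these points, namely $(\alpha+\beta)/(3\xi\eta)\neq0$.

\begin{lemma}[Closing a convex core]\label{lem:closing}
Consider a core with $\xi<2\eta$ and $\eta<2\xi$, and let
\[
p:=\frac{(2\eta-\xi,\ 2\xi-\eta)}{\xi^2-\xi\eta+\eta^2}.
\]
For $z$ close to $p$, adding $(v,z,u)$, $(v,\bar z,z)$ and $(u,z,z')$ gives a triangulation. On it, $x$ has a unique odd extension that satisfies the vertex equations at $v$ and $u$. Set $\omega_v:=x_{vz}\nu_{vz}$ and $\omega_u:=x_{uz}\nu_{uz}$. The extension satisfies all triangle equations if and only if
\begin{equation}\label{eq:F}
F(z):=\beta A\,\frac{\omega_v}{\xi}+\alpha B\,\frac{\omega_u}{\eta}=0.
\end{equation}
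For $z=p$, the extension is a mode.
\end{lemma}

\begin{proof}
The three new triangles are positively oriented when $\alpha\xi+\beta\eta-1$, $A\xi-2$ and $B\eta-2$ are positive. At $z=p$, each of these equals $(2\xi-\eta)(2\eta-\xi)/(\xi^2-\xi\eta+\eta^2)>0$. We have
\begin{equation}\label{eq:Nclosing}
N_{vz}=-\frac{n_v(\xi,\eta)}{\xi\eta},\qquad N_{uz}=-\frac{n_u(\xi,\eta)}{\xi\eta},
\end{equation}
and $p$ is the only point $z$ at which both vanish. By \eqref{eq:sumN}, $\nu_{zv}$ and $\nu_{zu}$ are positive for $z$ near $p$. Hence \eqref{eq:Vaxis} determines $x_{vz}$ and $x_{uz}$ as smooth functions of $z$.

In \eqref{eq:identity}, only the orbit of the triangle $(v,z,u)$ remains on the left, and only the orbit of $z$ on the right. By \eqref{eq:cubic}, $x_{vu}+x_{vz}+x_{uz}$ equals $F(z)$ up to a nonzero factor. For $z=p$ we have $\omega_v=\omega_u=0$, so $F(p)=0$ and the vertex equation at $z$ holds as well.
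\end{proof}

\begin{lemma}[Building a larger core]\label{lem:transfer}
Consider a symmetric triangulation with boundary vertices $\G z$, in which the interior edges at $z$ are $zv$ and $zu$. Let $x$ be odd and satisfy all the equations \eqref{eq:T} and \eqref{eq:V}, except that \eqref{eq:V} fails on $\G z$. Let $\xi_1,\eta_1>0$ satisfy
\begin{gather}
\alpha B\xi_1-\beta A\eta_1=\alpha B\xi-\beta A\eta,\label{eq:line}\\
A\xi_1<2,\quad B\eta_1<2,\quad \alpha\xi_1+\beta\eta_1<1,\quad n_v(\xi_1,\eta_1)\neq0,\quad n_u(\xi_1,\eta_1)\ne0.\label{eq:open}
\end{gather}
Set $v_1:=(1/\xi_1,0)$, $u_1:=(0,1/\eta_1)$, and add $(z,v_1,u_1)$, $(\bar z,v_1,z)$ and $(z,u_1,z')$. Then $x$ extends to a core, and there is $\kappa\ne0$ such that
\begin{equation}\label{eq:newx}
x_{zv_1}=-\kappa\,\frac{B(2-A\xi_1)}{n_v(\xi_1,\eta_1)},\qquad
x_{zu_1}=\kappa\,\frac{A(2-B\eta_1)}{n_u(\xi_1,\eta_1)},\qquad
x_{v_1u_1}=-x_{zv_1}-x_{zu_1}.
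\end{equation}
\end{lemma}

\begin{proof}
Expanding the determinants gives
\begin{equation}\label{eq:areas}
\begin{gathered}
{[z,v_1,u_1]}=\frac{1-\alpha\xi_1-\beta\eta_1}{\xi_1\eta_1},\qquad
[\bar z,v_1,z]=\frac{\beta(2-A\xi_1)}{\xi_1},\qquad
[z,u_1,z']=\frac{\alpha(2-B\eta_1)}{\eta_1},\\
N_{v_1z}=\frac{n_v(\xi_1,\eta_1)}{\xi_1\eta_1},\quad
N_{u_1z}=\frac{n_u(\xi_1,\eta_1)}{\xi_1\eta_1},\quad
N_{zv_1}=\frac{\beta(1-A\eta_1)}{\eta_1},\quad
N_{zu_1}=\frac{\alpha(1-B\xi_1)}{\xi_1}.
\end{gathered}
\end{equation}
In particular, the new triangles are positively oriented.

With $\omega_v$ and $\omega_u$ as in Lemma \ref{lem:closing}, identity \eqref{eq:identity} on the given triangulation yields \eqref{eq:F}. So $(\omega_v,\omega_u)=\mu\,(\alpha B\xi,-\beta A\eta)$ for some $\mu$, and $\mu\neq0$ since the equation at $z$ fails. Define $x_{zv_1}$ and $x_{zu_1}$ by
\[
(x_{zv_1}\nu_{v_1z},\ x_{zu_1}\nu_{u_1z})=-\mu\,(\alpha B\xi_1,\ -\beta A\eta_1).
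\]
The last two components of \eqref{eq:V} at $z$ then hold, and the first one is \eqref{eq:line}. Define $x_{v_1u_1}$ by the triangle equation. By \eqref{eq:areas}, we obtain \eqref{eq:newx} with $\kappa=\mu\alpha\beta(1-\alpha\xi_1-\beta\eta_1)$.
\end{proof}

Apply Lemma \ref{lem:transfer} to $x^\star$ on the part of $\Ts$ enclosed by the orbit of $(10,1)$. Condition \eqref{eq:line} becomes $80\xi_1-14\eta_1=1$. Dropping the index, we obtain a smooth family of cores $\mathcal{C}(\xi,\eta)$ with $18$ vertices, for $(\xi,\eta)$ on this line and close to $(1/66,1/66)$. Closing $\mathcal{C}(1/66,1/66)$ by Lemma \ref{lem:closing} gives back $\Ts$ and $x^\star$.

\begin{lemma}[Moving the closing point]\label{lem:curve}
Apply Lemma \ref{lem:closing} to $\mathcal{C}(\xi,\eta)$ with $(\xi,\eta)$ close enough to $(1/66,1/66)$, and set
\[
\psi(z):=\alpha B\xi-\beta A\eta-\alpha+\beta.
\]
There are points $z$ arbitrarily close to $p$ such that $F(z)=0$ and $\psi(z)>0$, with $\psi(z)\to0$ as $z\to p$. At these points $\omega_v\ne0$ and $\omega_u\ne0$, so Lemma \ref{lem:transfer} applies.
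\end{lemma}

\begin{proof}
At $z=p$ we have $(A,B)=3(\eta,\xi)/(\xi^2-\xi\eta+\eta^2)$, and substitution gives $\psi(p)=0$.

Take first $\xi=\eta=1/66$. Then $\psi=(\alpha-\beta)(\xi(\alpha+\beta)-1)$, so $\mathrm d\psi(p)$ is nonzero and vanishes on $(1,1)$. On the diagonal $\alpha=\beta$, the functions $\nu_{vz}$ and $\nu_{uz}$ coincide by symmetry, and they have a simple zero at $p$ by \eqref{eq:Nclosing}. The derivative of $F$ at $p$ along $(1,1)$ is therefore a nonzero multiple of $x^\star_{vp}+x^\star_{up}\ne0$.

Thus $\mathrm dF(p)$ and $\mathrm d\psi(p)$ are independent. This persists for nearby $(\xi,\eta)$, as does $x_{vp}x_{up}\neq0$. So $(F,\psi)$ are local coordinates centred at $p$, which proves the first claim.

For $z\ne p$ close to $p$, at least one of $\omega_v$, $\omega_u$ is nonzero by \eqref{eq:Nclosing}. If $F(z)=0$, both are.
\end{proof}

\subsection{Proof of Theorem \ref{th:norepair}(i)}\label{sec:nondegenerate}

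i) \emph{The mesh.} Fix a core $\mathcal{C}(\xi,\eta)$ with $\xi>\eta$ and $(\xi,\eta)$ close to $(1/66,1/66)$. Its point $p$ satisfies $\beta>\alpha$. Take $z$ as in Lemma \ref{lem:curve} and set
\begin{equation}\label{eq:outer}
\xi_1:=\frac{2\psi(z)}{3\alpha\beta},\qquad \eta_1:=\frac{\beta-\alpha}{\beta A}+\frac{\alpha\xi_1}{2\beta}.
\end{equation}
Since $B-A/2=3\beta/2$, condition \eqref{eq:line} holds. As $z\to p$,
\begin{equation}\label{eq:limits}
\xi_1\to0^+,\qquad \eta_1\to\frac{\beta-\alpha}{\beta A}>0,\qquad
n_v(\xi_1,\eta_1)\to\frac BA,\qquad n_u(\xi_1,\eta_1)\to\frac{\alpha B}{\beta A},
\end{equation}
with the limits evaluated at $p$. Hence \eqref{eq:open} and $\eta_1>2\xi_1$ hold for $z$ close to $p$.

Lemma \ref{lem:transfer} gives a core with $30$ vertices. As $[v_1,v_1',u_1]=(\eta_1-2\xi_1)/(\xi_1^2\eta_1)>0$, we can add the triangle $(v_1,v_1',u_1)$. The result triangulates the triangle with vertex set $\G v_1$. We set $x=0$ on its boundary.
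\medskip\\
ii) \emph{The mode.} Only the vertex equations at $u_1$ and $v_1$ remain to be checked. We have $N_{v_1u_1}=(1-B\xi_1)/\xi_1^2$. Together with \eqref{eq:areas}, this shows that the equation at $u_1$ is, up to a nonzero factor,
\[
\alpha(\eta_1-2\xi_1)\,x_{zu_1}+(2-B\eta_1)\,x_{v_1u_1}=0.
\]
Eliminating $x_{v_1u_1}$ turns it into $2n_u(\xi_1,\eta_1)\,x_{zu_1}+(2-B\eta_1)\,x_{zv_1}=0$. By \eqref{eq:newx}, this amounts to
\[
0=2A\,n_v(\xi_1,\eta_1)-B(2-A\xi_1)=2(\alpha-\beta)-A\alpha\xi_1+2A\beta\eta_1,
\]
which is the definition of $\eta_1$ in \eqref{eq:outer}.

Only the orbit of $v_1$ now remains in \eqref{eq:identity}. By \eqref{eq:cubic}, its contribution is a nonzero multiple of the sum in \eqref{eq:Vaxis} at $v_1$, which therefore vanishes. Thus $x$ is a nonzero mode.
\medskip\\
iii) \emph{Non-degeneracy.} On an edge that crosses an axis, the two numbers $N$ are equal by symmetry, and so positive by \eqref{eq:sumN}. On the other edges of $\mathcal{C}(\xi,\eta)$, they are close to the nonzero values in the first six rows of Table \ref{tab:data}. The edges $vz$ and $uz$ are non-degenerate because $\omega_v$, $\omega_u$, $\nu_{zv}$ and $\nu_{zu}$ are nonzero. For $zv_1$ and $zu_1$, use \eqref{eq:areas} and \eqref{eq:limits}, noting that $A\eta_1\to1-\alpha/\beta\ne1$. Finally, $N_{v_1u_1}\neq0$ and $N_{u_1v_1}=-n_u(\xi_1,\eta_1)/(\xi_1\eta_1)\ne0$.

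Hence $\sigma=0$ while $\dim X(\Th)\ge1$, and Lemma \ref{lem:reduction} concludes the proof.\qed

\subsection{Proof of Theorem \ref{th:norepair}(ii)}\label{sec:nonlocal}

We build a mode that runs through arbitrarily many layers and is destroyed by moving any one of them.
\medskip\\
i) \emph{A core with a small boundary value.} Start from $\mathcal{C}(1/66,1/66)$, and let $z\to p=(66,66)$ through points given by Lemma \ref{lem:curve}. We have $\alpha\ne\beta$ because $\psi(z)\neq0$. The line \eqref{eq:line} tends to the diagonal, so we can choose on it $(\xi_1,\eta_1)\to(1/264,1/264)$. Condition \eqref{eq:open} holds in the limit.

Apply Lemma \ref{lem:transfer}, and rescale $x$ so that $\kappa=1$. By \eqref{eq:newx}, $x_{zv_1}$ and $x_{zu_1}$ have opposite nonzero limits. Therefore $\vartheta:=x_{v_1u_1}\to0$.

We can also ensure that $\vartheta\ne0$. Indeed, $\vartheta\,n_vn_u$ is a polynomial in $(\xi_1,\eta_1)$ with quadratic part $AB(\beta\eta_1^2-\alpha\xi_1^2)$. In the direction $(\beta A,\alpha B)$ of the line \eqref{eq:line}, this part equals $AB\alpha\beta(\alpha^3-\beta^3)\ne0$. So $\vartheta$ vanishes at no more than two points of the line, which we avoid.
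\medskip\\
ii) \emph{A long zigzag.} Fix $n\ge4$. Let $y_0,y_1$ be $v_1,u_1$, in an order chosen below. Let $y_2,\dots,y_n$ be further points on the two axes, with $y_{j+2}$ on the same axis as $y_j$. Denote by $1/\zeta_j$ the nonzero coordinate of $y_j$, and assume that $\delta_j:=\zeta_j-\zeta_{j+2}>0$. Add the triangles with vertices $y_j,y_{j+1},y_{j+2}$ for $0\le j\le n-2$, and set
\[
x_{y_jy_{j+1}}:=(-1)^j\vartheta,\qquad x_{y_jy_{j+2}}:=0.
\]
The triangle equations hold.

To write the vertex equations, let $a=(1/\zeta,0)$ be a vertex of a triangle $T$ whose opposite side, once extended, meets the first axis at $(1/\zeta_T,0)$. Set $\ell_T:=1/(\zeta_T-\zeta)$, with $\ell_T:=0$ if this point is the origin. The barycentric coordinate of $a$ in $T$ has $\alpha$-derivative $\zeta+\zeta^2\ell_T$. On the triangles $T$ and $T'$ to the left and right of an edge $ab$, the barycentric coordinates of $a$ differ by the affine function $\nu_{ba}[a,\cdot,b]$. Differentiating gives
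\[
\nu_{ba}\,\beta_b=\zeta^2(\ell_T-\ell_{T'}).
\]
The second axis is treated by exchanging the coordinates. The equations \eqref{eq:Vaxis} at $y_0,\dots,y_{n-2}$ thus read
\begin{gather}
r_0+\vartheta\zeta_0^2\Big(\ell_0+\frac1{\delta_0}\Big)=0,\qquad
r_1+\vartheta\zeta_1^2\Big(\ell_1-\frac1{\delta_1}\Big)=0,\label{eq:start}\\
\frac{x_{y_{j-1}y_j}}{\delta_{j-2}}+\frac{x_{y_jy_{j+1}}}{\delta_j}=0\qquad(2\le j\le n-2).\label{eq:zigzag}
\end{gather}
Here $r_i$ is the contribution of the edge $y_iz$, and $\ell_i$ is the value of $\ell_T$ at $y_i$ for $T=(z,v_1,u_1)$.

As $z\to p$, the $\ell_i$ stay bounded. By step i) and \eqref{eq:areas}, $r_0$ and $r_1$ have opposite nonzero limits. Order $y_0,y_1$ so that $r_0/\vartheta<0<r_1/\vartheta$. Then \eqref{eq:start} determines $\delta_0$ and $\delta_1$, which are positive and tend to $0$. Setting $\delta_j:=\delta_{j-2}$ solves \eqref{eq:zigzag}.

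For $z$ close enough to $p$, all of $\zeta_0,\dots,\zeta_n$ are close to $1/264$. We then have a core, bounded by the images of $y_{n-1}y_n$, to which Lemma \ref{lem:closing} applies. Closing it gives a triangulation $\mathcal{T}^n$ and an odd mode with $x_{y_0y_1}\ne0$.
\medskip\\
iii) \emph{The dimension of $X(\mathcal{T}^n)$ is bounded.} Let $E$ be the set of images of the edges $y_jy_{j+1}$ and $y_jy_{j+2}$ with $2\le j\le n-2$. The number $M$ of edges outside $E$ does not depend on $n$.

Let $x$ be a mode, not necessarily odd, that vanishes outside $E$. We show by induction on $j=2,\dots,n-2$ that $x$ vanishes on all edges at the images of $y_j$. By the induction hypothesis, only three edges can contribute to the equation at such a vertex. They lead to one image of $y_{j+2}$ and two images of $y_{j+1}$. These three points are not collinear, since $\zeta_{j+2}\ne2\zeta_{j+1}$. This also gives $\nu_{y_{j+2}y_j}\ne0$, while $\nu_{y_{j+1}y_j}=\zeta_j^2\zeta_{j+1}/\delta_j\neq0$. So \eqref{eq:V} forces the three values of $x$ to vanish.

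Hence $x=0$, and $m:=\dim X(\mathcal{T}^n)\le M$.
\medskip\\
iv) \emph{Moving one layer lowers the dimension.} For $2\le j\le n-2$, let $\mathcal{T}^n_j$ be the symmetric triangulation obtained by a small nonzero change of $\zeta_j$. Consider the linear form
\[
Y(x):=\sum_{g\in\G}\det(g)\,x_{g(y_0)g(y_1)}.
\]
By step ii), $X(\mathcal{T}^n)\cap\ker Y$ has dimension $m-1$.

On $\mathcal{T}^n_j$, an odd mode vanishes on the edges along the axes. By \eqref{eq:T}, it satisfies $x_{y_iy_{i+1}}=(-1)^ix_{y_0y_1}$ for all $i$. As now $\delta_{j-2}\ne\delta_j$, equation \eqref{eq:zigzag} gives $x_{y_0y_1}=0$. The signed average over $\G$ of any mode is an odd mode, so $Y$ vanishes on all of $X(\mathcal{T}^n_j)$.

The dimension of the kernel of a matrix cannot increase under a small perturbation. Applying this to the system made of \eqref{eq:T}, \eqref{eq:V} and $Y=0$, we get
\begin{equation}\label{eq:drop}
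\dim X(\mathcal{T}^n_j)=\dim\big(X(\mathcal{T}^n_j)\cap\ker Y\big)\le m-1.
\end{equation}
v) \emph{Conclusion.} Assume that \eqref{eq:local} holds. Take $n$ large enough to choose indices $j_0,\dots,j_M$ in $[2,n-2]$ that differ pairwise by more than $4R$. Let $\widetilde{\mathcal{T}}$ be obtained from $\mathcal{T}^n$ by making the $M+1$ corresponding changes at once, each being small enough for $\widetilde{\mathcal{T}}$ to be a triangulation.

A path between images of $y_i$ and $y_j$ has at least $|i-j|/2$ edges. Each term of \eqref{eq:local} is therefore affected by at most one of the changes, and their effects on the dimension add up. Since $V_B$ and $V_I$ do not change, \eqref{eq:dim} and \eqref{eq:drop} yield
\[
\dim X(\widetilde{\mathcal{T}})=m+\sum_{i=0}^M\big(\dim X(\mathcal{T}^n_{j_i})-m\big)\le m-(M+1)<0,
\]
which is impossible.\qed

\subsection{Comparison with fully discrete constructions}

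On a triangulation, the middle space of the lowest-order complex DS($0$) of \cite{DDHL25} has the degrees of freedom of $S^0_2(\Th)^2$, namely vertex values and edge averages. Its discrete rotor is piecewise constant, and the complex has the de Rham cohomology on every mesh. It is observed in \cite{DDHL25} that these unknowns allow a rotor of one degree higher, but that exactness of the tail is then no longer ensured.

On triangles, the full rotor of the quadratic field is the last map of \eqref{eq:stokes}, and our results describe what is lost by using it. Nothing is lost on acute meshes of convex polygons. In general, the cokernel can be nonzero without any degenerate edge, and its dimension is not a sum of local contributions.

\begin{remark}[Spurious pressures]
By Lemma \ref{lem:reduction} and a rotation, there is a nonzero $q\in\mathcal{P}^1(\Ts)$ orthogonal to the divergence of every continuous piecewise quadratic field on $\Ts$. Extended by zero, $q$ is a spurious pressure for the quadratic Scott--Vogelius pair on any mesh containing $\Ts$, whatever the boundary conditions on the velocity.
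\end{remark}

\begin{remark}[Remaining questions]
By \cite{Bil88,Whi91}, the vertex positions for which \eqref{eq:conjecture} fails are non-generic. We do not characterise them, and we do not claim that $24$ is the smallest number of vertices of a counterexample.
\end{remark}

\appendix

\section{Notation}

\begin{center}
\begin{tabular}{lll}
\toprule
Symbol & Meaning & Definition\\
\midrule
$D_T$ & Twice the area of $T$ & Section \ref{sec:setting}\\
$N_{ab}$, $\nu_{ab}$ & Convexity at $a$ of the two triangles sharing $ab$ & \eqref{eq:nu}\\
$c_{ab}$, $m_T$ & Bernstein--B\'ezier coefficients & Section \ref{sec:setting}\\
$X(\Th)$ & Space of modes & \eqref{eq:T}, \eqref{eq:V}\\
$\bar a$, $a'$, $\G$ & Reflected points and symmetry group & Section \ref{sec:counterexample}\\
$\Ts$, $x^\star$ & The counterexample and its mode & Section \ref{sec:mesh}, Table \ref{tab:data}\\
\bottomrule
\end{tabular}
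\end{center}

\begin{thebibliography}{99}

\bibitem{AZ18} M.~Aigner and G.~M.~Ziegler. \emph{Proofs from THE BOOK}, 6th ed. Springer, 2018. Chapters ``Three applications of Euler's formula'' and ``Cauchy's rigidity theorem''.

\bibitem{Alf00} P.~Alfeld. Bivariate spline spaces and minimal determining sets. \emph{J. Comput. Appl. Math.} 119 (2000), 13--27.

\bibitem{APS87} P.~Alfeld, B.~Piper, and L.~L.~Schumaker. An explicit basis for $C^1$ quartic bivariate splines. \emph{SIAM J. Numer. Anal.} 24 (1987), 891--911.

\bibitem{AS90} P.~Alfeld and L.~L.~Schumaker. On the dimension of bivariate spline spaces of smoothness $r$ and degree $d=3r+1$. \emph{Numer. Math.} 57 (1990), 651--661.

\bibitem{AH21} D.~N.~Arnold and K.~Hu. Complexes from complexes. \emph{Found. Comput. Math.} 21 (2021), 1739--1774.

\bibitem{AQ92} D.~N.~Arnold and J.~Qin. Quadratic velocity/linear pressure Stokes elements. In: \emph{Advances in Computer Methods for Partial Differential Equations VII}, 1992, 28--34.

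\bibitem{Bil88} L.~J.~Billera. Homology of smooth splines: generic triangulations and a conjecture of Strang. \emph{Trans. Amer. Math. Soc.} 310 (1988), 325--340.

\bibitem{DDHL25} D.~A.~Di Pietro, J.~Droniou, K.~Hu, and A.~Leroy. Design and homological analysis of twisted and BGG Stokes-de Rham complexes on polygonal meshes. arXiv:2507.17333, 2025.

\bibitem{Far06} G.~Farin. Dimensions of spline spaces over unconstricted triangulations. \emph{J. Comput. Appl. Math.} 192 (2006), 320--327.

\bibitem{LS07} M.-J.~Lai and L.~L.~Schumaker. \emph{Spline Functions on Triangulations}. Cambridge University Press, 2007.

\bibitem{MS75} J.~Morgan and R.~Scott. A nodal basis for $C^1$ piecewise polynomials of degree $n\ge5$. \emph{Math. Comp.} 29 (1975), 736--740.

\bibitem{SS02} H.~Schenck and P.~Stiller. Cohomology vanishing and a problem in approximation theory. \emph{Manuscripta Math.} 107 (2002), 43--58.

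\bibitem{SSY20} H.~Schenck, M.~Stillman, and B.~Yuan. A new bound for smooth spline spaces. \emph{J. Comb. Algebra} 4 (2020), 359--367.

\bibitem{Sch79} L.~L.~Schumaker. On the dimension of spaces of piecewise polynomials in two variables. In: \emph{Multivariate Approximation Theory}, Birkh\"auser, 1979, 396--412.

\bibitem{SV85} L.~R.~Scott and M.~Vogelius. Norm estimates for a maximal right inverse of the divergence operator in spaces of piecewise polynomials. \emph{RAIRO Mod\'el. Math. Anal. Num\'er.} 19 (1985), 111--143.

\bibitem{Str73} G.~Strang. Piecewise polynomials and the finite element method. \emph{Bull. Amer. Math. Soc.} 79 (1973), 1128--1137.

\bibitem{Whi91} W.~Whiteley. A matrix for splines. In: \emph{Progress in Approximation Theory}, Academic Press, 1991, 821--828.

\bibitem{YS19} B.~Yuan and M.~Stillman. A counter-example to the Schenck--Stiller ``$2r+1$'' conjecture. \emph{Adv. in Appl. Math.} 110 (2019), 33--41.

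\end{thebibliography}

\end{document}
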